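# The Altshuler–Shklovskii and Dyson–Mehta laws as the mesoscopic level statistics of the weakly disordered Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Anderson model with coupling $\lambda$ on a discrete torus of side $L$ in two and three dimensions, at energies with a convex Fermi surface. We study smooth eigenvalue counts in a window of width $\eta$ as $\lambda\to0$, in the diffusive regime $L\gg\lambda^{-2}$, $\lambda^{2+2\kappa}\le\eta\ll\lambda^2$. We prove that they are asymptotically Gaussian, with the variance predicted by Altshuler and Shklovskii. Below the Thouless energy this is the Dyson–Mehta variance of the Gaussian orthogonal ensemble, or of the unitary ensemble if a flux breaks time reversal. The single site distribution is only required to have finite moments.

## 1 Introduction

The energy levels of an electron in a disordered metal vary from sample to sample, but they are far from independent. The number of levels in an energy window fluctuates much less than it would for a Poisson process.

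In 1986 Altshuler and Shklovskii [AS] predicted the size of these fluctuations from the classical diffusion of the electron. Let $L$ be the size of the sample, $D$ the diffusion constant and $\eta$ the width of the window. If $\eta$ is below the Thouless energy $D/L^2$, the variance of a smooth count should be the universal constant found by Dyson and Mehta [DM] for random matrices. Above the Thouless energy it should grow like $(\eta L^2/D)^{d/2}$. Erdős and Knowles [EK] proved formulas of this type for random band matrices. For the Anderson model itself they have, to our knowledge, remained open.

We prove both laws, and the crossover between them, for the weakly disordered Anderson model in $d=2,3$. With $\lambda$ the coupling constant, we put
$$\varepsilon:=\lambda^2,\qquad \Lambda:=\varepsilon L,\qquad u:=\eta/\varepsilon .$$
The mean free path and the mean free time are of order $\varepsilon^{-1}$. Thus the *diffusive regime* is $\Lambda\gg1$, $u\ll1$.

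### 1.1 Definitions

Let $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$. We write $|x|$ for the distance from the origin and $\langle x\rangle=1+|x|$. The measure $dp$ is the Lebesgue measure on $[-\pi,\pi]^d$, normalized to mass one.

The Hamiltonian on $\ell^2(\mathbb T_L)$ is $H=H_0+\lambda V$, where $V$ is multiplication by a random potential $V_x$ and
$$(H_0\psi)(x)=\sum_{j=1}^d\Big(e^{i\varphi_j/L}\psi(x+\mathbf e_j)+e^{-i\varphi_j/L}\psi(x-\mathbf e_j)\Big).$$
The vector $\varphi\in\mathbb R^d$ is an Aharonov–Bohm flux. The usual Anderson model is $\varphi=0$.

The dispersion relation is $e(p)=2\sum_j\cos p_j$. At a fixed energy $E$ we define
$$\rho=\int\delta(e(p)-E)\,dp,\qquad \rho_2=\int|\nabla e(p)|^2\delta(e(p)-E)\,dp .$$
The collision rate, the diffusion constant and the Thouless energy are
$$\gamma=2\pi\rho\varepsilon,\qquad D=\frac{\rho_2}{d\rho\gamma},\qquad E_{\rm Th}=\frac D{L^2}.$$

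For a test function $f$, with $\widehat f(\tau)=\int f(x)e^{-i\tau x}dx$, the *linear statistic* is
$$Y=\operatorname{Tr}f\Big(\frac{H-E}{\eta}\Big).$$
Let $Q$ consist of the points $2\pi n/L$ and the points $(2\pi n+2\varphi)/L$, $n\in\mathbb Z^d$. A point in both lists is counted twice. The *Altshuler–Shklovskii variance* is
$$\mathcal V=\frac1{4\pi^2}\int_{-\infty}^\infty|\tau|\,|\widehat f(\tau)|^2\sum_{q\in Q}e^{-D|q|^2|\tau|/\eta}\,d\tau . \tag{1.1}$$

### 1.2 Assumptions

The variables $V_x$ are real, independent and identically distributed, with
$$\mathbf EV_x=0,\qquad \mathbf EV_x^2=1,\qquad \mathbf E|V_x|^n<\infty\ \text{ for all }n. \tag{1.2}$$
The uniform, Gaussian and Bernoulli distributions are included. We assume
$$d\in\{2,3\},\qquad 2d-4<|E|<2d . \tag{1.3}$$
For $d=2$ this is the whole open band except its centre. For $d=3$ it is the part of the band where the Fermi surface is convex. The function $f\in C_c^\infty(\mathbb R)$ is real and not identically zero.

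### 1.3 Main Theorem

**Theorem 1.1.** *Assume (1.2) and (1.3). There is $\kappa=\kappa(d,E)>0$ with the following property. Fix $f$ and $0<\alpha<\kappa$. Let $\varepsilon\to0$, and let $L,\eta,\varphi$ depend on $\varepsilon$ in any way such that*
$$\varepsilon^{-1-\alpha}\le L\le\varepsilon^{-1/\alpha},\qquad \varepsilon^{1+\kappa}\le\eta\le\varepsilon^{1+\alpha}. \tag{1.4}$$
*Then $\operatorname{Var}Y=\mathcal V\,(1+O(\varepsilon^{\alpha/5}))$, and $(Y-\mathbf EY)/\sqrt{\mathcal V}$ converges in distribution to a standard Gaussian variable.*

**Corollary 1.2.** *In the setting of Theorem 1.1 the following hold.*

*(a) (Dyson–Mehta law.) If $\eta/E_{\rm Th}\to0$ and $\varphi$ is fixed, then $Y-\mathbf EY$ converges, without normalization, to a centred Gaussian variable with variance*
$$\frac1{2\beta\pi^2}\int|\tau|\,|\widehat f(\tau)|^2d\tau .$$
*Here $\beta=1$ if $\varphi\in\pi\mathbb Z^d$ and $\beta=2$ otherwise.*

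*(b) (Altshuler–Shklovskii law.) If $\eta/E_{\rm Th}\to\infty$, then*
$$\operatorname{Var}Y=\frac{1+o(1)}{2\pi^2}\Big(\frac{\eta}{4\pi E_{\rm Th}}\Big)^{d/2}\int|\tau|^{1-d/2}|\widehat f(\tau)|^2d\tau .$$

The corollary follows from (1.1) by dominated convergence, after Poisson summation in case (b). Both regimes occur within (1.4) if $\alpha<\kappa/2$.

*Remark 1.* The variance in (a) is that of the mesoscopic statistics of the GOE and the GUE (see [HK]). It depends neither on $d$, nor on $E$, nor on the law of $V$. A Poisson process with density $\rho L^d$ would give a variance of order $\eta L^d$, which diverges like a power of $1/\varepsilon$. The flux dependence was predicted in [DuM].

*Remark 2.* In the localized regime the eigenvalues of the Anderson model are locally Poissonian [Mi]. Central limit theorems for macroscopic test functions are proved in [GW]. Valkó and Virág [VV] obtained GOE statistics along certain sequences of long thin boxes at very weak disorder. Moy [Mo] obtained the random matrix variance, on logarithmic time scales, for random perturbations of operators whose classical flow is Anosov. In Theorem 1.1 the sample is a cube much larger than the mean free path, and the unperturbed motion is integrable.

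*Remark 3.* Diffusion of the electron beyond the kinetic time was proved in [ESY] for $d\ge3$. For the resolvent it was proved in [BDH] for $d\ge2$, with explicit exponents. A proof at fixed weak disorder in $d=3$ is proposed in the recent preprint [G]. These results describe the spatial distribution of the electron to leading order. The present problem requires a different precision: in (a) we identify a fluctuation of order one in a sum over $L^d$ sites.

*Remark 4.* Our strategy is the one used by Erdős [E] for an electron in a phonon field. Immediate recollisions are resummed, and the expansion is continued until a trivial bound on the full evolution controls the remainder. The graphs are graded by a complexity. Few graphs have low complexity, while a complex graph contains many separate places, each of which yields a small factor. In [E] these places are peaks of a permutation. Here they are mutually non-adjacent bonds.

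Grading by the number of non-ladder vertices comes from [ESY], and the collapsing of ladders from [EK]. The resummation is the coherent potential of [So], with the Ward identity of [Ve]. The power counting in Section 5.3 is standard in field theory [R]; see [El] for its use near the band edge of the Anderson model. The new step is Proposition 5.3. It is proved in position space, where it gives the sharp prefactor $\Lambda^d$ for closed graphs.

*Remark 5.* The exponent $\kappa$ is small and we do not optimize it. The theorem does not reach the scale of the level spacing. It does not treat $L\to\infty$ at fixed $\lambda$, or the energies $|E|\le2$ in $d=3$.

*Convention.* Constants $c,C$ may depend on $d,E,f,\alpha$ and the law of $V$. The exponent $C$ in powers $N^C$ of the parameter $N$ below is absolute, and $c_1,c_2$ depend only on $d,E$. We write $A\lesssim B$, or $A=\widetilde O(B)$, if $|A|\le C|\log\varepsilon|^CB$. A quantity is *negligible* if it is $O(\varepsilon^n)$ for every $n$. We always take $\varepsilon$ small, and we put
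$$a=\frac{d-1}2,\qquad M=1+u^{d/2}\Lambda^d .$$
By (1.1), $cM\le\mathcal V\le CM$.

## 2 Structure of the proof

We take $\kappa\le1/100$ and stop the expansion at the order
$$N=\lceil\varepsilon^{-3\kappa}\rceil .$$

We begin with two reductions. Adding $\pi L$ to each $\varphi_j$ changes the sign of $H_0$ and preserves $Q$. We may therefore assume $E>0$. Next, the event $\max_x|V_x|>N$ has negligible probability, and $|Y|\le CL^d$. Replacing $V_x$ by $V_x\mathbf 1(|V_x|\le N)$ thus changes $Y$ negligibly in $L^2$. From now on $|V_x|\le N$, and the first two identities in (1.2) hold up to negligible errors.

### 2.1 Resummation of immediate recollisions

Let $G_w=(H_0-w)^{-1}$, with kernel $G_w(x-y)$. Put
$$\theta(w)=G_w(0),\qquad G^\circ_w=G_w-\theta(w),\qquad \theta_0=\int\frac{dp}{e(p)-E-i0}.$$
Then $\operatorname{Im}\theta_0=\pi\rho>0$. If $|w-E|\le C\varepsilon$ and $\operatorname{Im}w\ge c\varepsilon$, Section 4.1 gives
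$$\theta(w)=\theta_0+O(\varepsilon),\qquad \partial_w\theta(w)=O(1). \tag{2.1}$$

For $z$ in the disc $\mathbb D=\{|z-E|\le\pi\rho\varepsilon/4\}$ and $|\sigma-\varepsilon\theta_0|\le\pi\rho\varepsilon/4$, define
$$w=z+\sigma,\qquad U_x=\lambda V_x+\sigma,\qquad t_x=-\frac{U_x}{1+\theta(w)U_x}.$$
The variable $t_x$ sums all consecutive collisions at the site $x$. We choose $\sigma$ so that $\mathbf Et_x=0$, that is,
$$\sigma=-\lambda\mathbf EV_x+\theta\,\mathbf E\frac{U_x^2}{1+\theta U_x}.$$
The right side is analytic in $(z,\sigma)$ and equals $\varepsilon\theta_0+O(\varepsilon^{3/2})$. By Rouché's theorem there is a unique solution $\sigma(z)$, and it is analytic in $\mathbb D$. We have
$$\sigma(z)=\varepsilon\theta_0+O(\varepsilon^{3/2}),\qquad t_x=-\lambda V_x+O\big(\varepsilon(1+V_x^2)\big). \tag{2.2}$$
By Cauchy's estimate, $\partial_z\sigma=O(1)$ for $|z-E|\le C\eta$.

We use this branch when $\operatorname{Im}z>0$. When $\operatorname{Im}z<0$ we use the conjugate branch $\overline{\sigma(\bar z)}$, which is also analytic in $\mathbb D$.

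### 2.2 The expansion

Let $A=A(z)=G_w^\circ t$, where $t$ acts by multiplication. Since $t(1+\theta U)=-U$,
$$H-z=(H_0-w)(1+G_wU)=(H_0-w)(1-A)(1+\theta U). \tag{2.3}$$
Define
$$\Phi_1=-\sum_x\log(1+\theta U_x),\qquad \Phi_n=\frac1n\operatorname{Tr}A^n\quad(n\ge2),\qquad \Phi=\sum_{n=4}^N\Phi_n .$$
Take the logarithmic derivative of the determinant in (2.3), and use $\operatorname{Tr}A=0$. For $\operatorname{Im}z\neq0$ this gives
$$\operatorname{Tr}(H-z)^{-1}=(\partial_zw)\operatorname{Tr}G_w+\partial_z(\Phi_1+\Phi_2+\Phi_3+\Phi)+\mathcal R, \tag{2.4}$$
where $\mathcal R=\operatorname{Tr}\big[(1-A)^{-1}A^N\partial_zA\big]$. The first term in (2.4) is deterministic.

Only $\mathcal R$ contains the full Hamiltonian. By (2.3) and the self-adjointness of $H$, we have $\|(1-A)^{-1}\|\le C/|\operatorname{Im}z|$. Also $\|\partial_zA\|\le C\varepsilon^{-2}$ for $|z-E|\le C\eta$. Hence
$$|\mathcal R|\le C\varepsilon^{-2}|\operatorname{Im}z|^{-1}L^{d/2}\|A^N\|_{\rm HS}. \tag{2.5}$$

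### 2.3 Linear statistics and resolvents

Let $\tilde f$ be an almost analytic extension of $f$ [DS, Ch. 8]. It is smooth, compactly supported in $|\operatorname{Im}\zeta|\le1$, and satisfies $\tilde f(\bar\zeta)=\overline{\tilde f(\zeta)}$. The function $\bar\partial\tilde f$ vanishes to infinite order on the real axis. The Helffer–Sjöstrand formula states that
$$Y=\frac\eta\pi\int\bar\partial\tilde f(\zeta)\operatorname{Tr}(H-E-\eta\zeta)^{-1}d^2\zeta . \tag{2.6}$$
The region $|\operatorname{Im}\zeta|<\varepsilon^\kappa$ contributes a negligible amount. So we only need (2.4) on
$$\mathcal Z=\{z:\ |\operatorname{Re}z-E|\le C\eta,\ \ \varepsilon^\kappa\eta\le|\operatorname{Im}z|\le\eta\}.$$

## 3 Estimating the error terms: statement of the Main Lemma

We write $\operatorname{Cum}$ for the joint cumulant, which is linear in each argument.

**Lemma 3.1.** *If $\kappa$ is small enough, the following hold uniformly for spectral parameters in $\mathcal Z$. For the remainder,*
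$$\mathbf E|\mathcal R(z)|^2\ \text{ is negligible}. \tag{3.1}$$
*For the terms of low order,*
$$\operatorname{Var}\big(\eta\,\partial_z\Phi_n(z)\big)\lesssim u^2\Lambda^d,\qquad n=1,2,3. \tag{3.2}$$
*For every fixed $\ell\ge2$,*
$$\operatorname{Cum}\big(\Phi(z_1),\dots,\Phi(z_\ell)\big)=\mathbf 1(\ell=2)\,\mathcal L(z_1,z_2)+O(\varepsilon^{4\kappa}\Lambda^d). \tag{3.3}$$
*The function $\mathcal L$ is symmetric and analytic, and it vanishes if $z_1,z_2$ lie in the same half plane. If $\operatorname{Im}z_1>0>\operatorname{Im}z_2$ and $y=\min_i|\operatorname{Im}z_i|/\eta$, then*
$$\eta^2\partial_{z_1}\partial_{z_2}\mathcal L=\sum_{q\in Q}\frac{\eta^2}{\big(D|q|^2-i(z_1-z_2)\big)^2}+\widetilde O\big(y^{-4}(u+u^2\Lambda^d)\big). \tag{3.4}$$

We prove (3.1) and (3.3) in Section 5, (3.2) in Section 6, and (3.4) in Section 7.

*Proof of Theorem 1.1.* Since $d\le3$ and $\varepsilon^\kappa\le u\le\varepsilon^\alpha$,
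$$u+u^2\Lambda^d\le u^{1/2}M,\qquad \varepsilon^{4\kappa}\Lambda^d\le\varepsilon^{2\kappa}M .$$
Define the real random variable
$$X=\frac\eta\pi\int_{|\operatorname{Im}\zeta|\ge\varepsilon^\kappa}\bar\partial\tilde f(\zeta)\,(\partial_z\Phi)(E+\eta\zeta)\,d^2\zeta .$$
By (2.4), (2.6), (3.1) and (3.2),
$$\operatorname{Var}(Y-X)\lesssim u^{1/2}M . \tag{3.5}$$

Integration by parts in $\operatorname{Re}\zeta$ writes $X$ as the integral of $\Phi$ against a measure of bounded total variation. By (3.3), every cumulant of $X$ of order $\ell\ge3$ is $O(\varepsilon^{2\kappa}M)$. The error in (3.3) contributes the same amount to $\operatorname{Var}X$.

In the contribution of $\mathcal L$ we undo the integration by parts and use (3.4). The factor $y^{-4}$ is absorbed by $\bar\partial\tilde f$. The sum in (3.4) converges absolutely and is $O(y^{-2}M)$, so the cutoff on $\operatorname{Im}\zeta$ can then be removed at a negligible cost. With $z_i=E+\eta\zeta_i$, its terms are
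$$\int_0^\infty\tau\,e^{-D|q|^2\tau/\eta}e^{i\tau(\zeta_1-\zeta_2)}d\tau .$$
By Stokes' formula,
$$\frac1\pi\int_{\pm\operatorname{Im}\zeta>0}\bar\partial\tilde f(\zeta)\,e^{\pm i\tau\zeta}d^2\zeta=\pm\frac{\widehat f(\mp\tau)}{2\pi i}.$$
Adding the two choices of half planes, we obtain $\operatorname{Var}X=\mathcal V+\widetilde O(u^{1/2}M)$.

Since $\mathcal V\ge cM\ge c$, the cumulants of $(X-\mathbf EX)/\sqrt{\mathcal V}$ converge to those of a standard Gaussian. Together with (3.5), this proves both assertions. $\square$

## 4 Formulas

### 4.1 Estimates on the free Green function

For $x\in\mathbb Z^d$ let $G_w^\infty(x)=\int e^{ip\cdot x}(e(p)-w)^{-1}dp$. This function is even in $x$.

**Lemma 4.1.** *Let $w,w'$ be within $C\varepsilon$ of $E$, with imaginary parts at least $c\varepsilon$. Then*
$$|G_w^\infty(x)|\lesssim\langle x\rangle^{-a},\qquad |\partial_wG_w^\infty(x)|\lesssim\langle x\rangle^{-a}\min(\langle x\rangle,\varepsilon^{-1}), \tag{4.1}$$
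$$|G_w^\infty(x)|\le C\varepsilon^{-1}e^{-c\varepsilon|x|}. \tag{4.2}$$
*Moreover, for some $0<c_1\le1/2$,*
$$\sup_{b\in\mathbb Z^d,\ q\in\mathbb R^d}\Big|\sum_xG_w^\infty(x)G_{w'}^\infty(x+b)e^{iq\cdot x}\Big|\lesssim\varepsilon^{-1+c_1}. \tag{4.3}$$

*Proof.* Let $F_\omega(x)=\int e^{ip\cdot x}\delta(e(p)-\omega)dp$. For $\omega$ near $E$ the level surface has non-vanishing Gaussian curvature (Lemma A.1). The Fourier transform of a smooth density on such a surface is $O(\langle x\rangle^{-a})$ [St, Ch. VIII, §3]. Differentiation in $\omega$ inserts the factor $ix\cdot Z+\operatorname{div}Z$, where $Z=\nabla e/|\nabla e|^2$. Thus
$$|F_\omega(x)|\le C\langle x\rangle^{-a},\qquad|\partial_\omega F_\omega(x)|\le C\langle x\rangle^{1-a}.$$
Let $\chi_0$ be a smooth cutoff to a small fixed neighbourhood of $E$. For $j=1,2$,
$$\int\frac{e^{ip\cdot x}\,dp}{(e(p)-w)^j}=\int\frac{\chi_0(\omega)F_\omega(x)}{(\omega-w)^j}\,d\omega+O(\langle x\rangle^{-10}).$$
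We take absolute values, and for $j=2$ we may first integrate by parts. This gives (4.1). A shift of the $p$ contour by $ic\varepsilon x/|x|$ gives (4.2).

The sum in (4.3) equals
$$\int\frac{e^{ip\cdot b}\,dp}{(e(p+q)-w)(e(p)-w')},\qquad q\in[-\pi,\pi]^d .$$
Suppose first that $|q|\le q_0$, with $q_0$ small. Both denominators lie in the lower half plane, so we can combine them by $(AB)^{-1}=\int_0^1(rA+(1-r)B)^{-2}dr$. The functions $re(\cdot+q)+(1-r)e$ form a compact smooth family close to $e$. The proof of (4.1) applies uniformly to them. Its second bound shows that the integral is $\widetilde O(\varepsilon^{a-1})$, and $a\ge1/2$.

Now let $|q|\ge q_0$. By Lemma A.1, the analytic function $e(\cdot+q)-E$ does not vanish identically on the connected Fermi surface. By compactness in $(p,q)$, it has at each point a tangential derivative of bounded order that is bounded away from zero. The sublevel set estimate for such functions gives
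$$\big|\{p:\ |e(p)-E|\le r,\ |e(p+q)-E|\le r\}\big|\le Cr^{1+c_0},$$
with some $c_0=c_0(d,E)\in(0,1]$. Take $r\gg\varepsilon$. Outside this set one denominator is at least $r/2$, and the reciprocal of the other has $L^1$ norm $\widetilde O(1)$. So the integral is $\widetilde O(\varepsilon^{-2}r^{1+c_0}+r^{-1})$. Choose $c_1=c_0/3$ and $r=\varepsilon^{1-c_1}$. $\square$

By Poisson summation,
$$G_w(x)=\sum_{n\in\mathbb Z^d}e^{-i\varphi\cdot(x+Ln)/L}\,G_w^\infty(x+Ln). \tag{4.4}$$
By (4.2), $G_w^\infty$ is negligible beyond the distance $\varepsilon^{-1}|\log\varepsilon|^2\ll L$. Thus only the nearest image matters in (4.4), and Lemma 4.1 holds for $G_w$ on $\mathbb T_L$ as well. Since $F_\omega(0)$ is smooth near $E$, we also obtain (2.1).

For any kernel $K$ on $\mathbb T_L$ with $|K(x)|\le C\varepsilon|G_w(x)G_{w'}(\pm x)|$, summation gives
$$\sum_x|x|^j|K(x)|\lesssim\varepsilon^{-j}\quad(0\le j\le4),\qquad \|K\|_{\ell^{3/2}}^3\lesssim\varepsilon^d. \tag{4.5}$$

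### 4.2 The Ward identity

Let $z_1,z_2\in\mathbb D$ carry the upper and the lower branch, respectively. We label the corresponding quantities by $1$ and $2$. Put $s=\mathbf E\,t_1t_2$, with both factors at the same site. By (2.2), $s=\varepsilon(1+O(\lambda))$.

**Lemma 4.2.**
$$s\sum_xG_{w_1}^\circ(x)G_{w_2}^\circ(-x)=1-(1+s\theta_1\theta_2)\frac{z_1-z_2}{w_1-w_2}. \tag{4.6}$$

*Proof.* We have $U_i=-t_i/(1+\theta_it_i)$ and $U_1-U_2=\sigma_1-\sigma_2$. Clear the denominators and take expectations. Since $\mathbf Et_i=0$,
$$s(\theta_1-\theta_2)=(\sigma_1-\sigma_2)(1+s\theta_1\theta_2).$$
By the resolvent identity, the sum in (4.6) is $(\theta_1-\theta_2)/(w_1-w_2)-\theta_1\theta_2$. Now use $\sigma_i=w_i-z_i$. $\square$

For $z\in\mathcal Z$ let $\nu^2=\mathbf E|t_x|^2$ and $\mu^2=\nu^2\sum_x|G_w^\circ(x)|^2$. Taking $z_2=\bar z_1$ in (4.6) gives
$$\tfrac12\le\mu(z)^2\le1-c|\operatorname{Im}z|/\varepsilon\le1-c\varepsilon^{2\kappa}. \tag{4.7}$$

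### 4.3 Graphical representation

For $z\in\mathcal Z$ put $g=\nu G_w^\circ/\mu$, so that $A=\mu\,g\,(t/\nu)$. The *sign* of $g$ is the sign of $\operatorname{Im}z$. Let $\|\cdot\|_*$ be the norm of a kernel as a convolution operator on $\ell^2(\mathbb T_L)$, that is, the maximum modulus of its Fourier transform. Lemma 4.1 and $\|G_w\|\le C/\varepsilon$ give
$$\sum_x|g(x)|^2\le1,\qquad g(0)=0,\qquad|g(x)|\le N\varepsilon^{1/2}\langle x\rangle^{-a}, \tag{4.8}$$
$$\|g\|_*\le N\varepsilon^{-1/2},\qquad\|g_1(\pm\,\cdot)\,g_2(\pm\cdot+\,b)\|_*\le N\varepsilon^{c_1}. \tag{4.9}$$
The last bound holds for all $b$ and all choices of $\pm$, provided that $g_1$ and $g_2$ have the same sign.

The trace $\operatorname{Tr}A^n$ is a sum over $n$ sites arranged on a cycle. We call the $n$ places on the cycle *slots*. Each slot carries a factor $t/\nu$, and neighbouring slots are joined by an edge carrying $g$.

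We use the formula of Leonov and Shiryaev [LS]. It expresses the joint cumulant of several products as a sum over those partitions of all the factors that connect the products. Each partition contributes the product of the cumulants of its blocks. By independence, the cumulant of a block vanishes unless its slots sit at one site. Blocks of size one vanish because $\mathbf Et_x=0$.

We identify the slots of each block to a vertex and obtain a multigraph $\Gamma$ with signed, oriented edges. A block of size $n$ is a vertex of degree $2n$. Since $g(0)=0$, we discard graphs in which an edge joins a vertex to itself. Define
$$\operatorname{Val}(\Gamma)=\sum_{(x_v)}\ \prod_{e=(v,v')}g_e(x_v-x_{v'}),$$
where each vertex is summed over $\mathbb T_L$ without restriction. Then
$$\operatorname{Cum}\big(\Phi(z_1),\dots,\Phi(z_\ell)\big)=\sum_{n_1,\dots,n_\ell=4}^N\ \prod_{i=1}^\ell\frac{\mu(z_i)^{n_i}}{n_i}\sum_{\Gamma\text{ connected}}c(\Gamma)\operatorname{Val}(\Gamma), \tag{4.10}$$
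where $c(\Gamma)$ is the product of the single site cumulants. Different partitions are counted as different graphs. We call the graphs in (4.10) *closed*. Since $\ell\ge2$, they have at least eight edges.

For the remainder, we bound the last factor $t/\nu$ in $A^N$ by $CN$ and expand the second moment in cumulants. This gives
$$\mathbf E\|A^N\|_{\rm HS}^2\le CN^2\mu^{2N}\sum_{\Gamma\text{ open}}|c(\Gamma)\operatorname{Val}(\Gamma)|. \tag{4.11}$$
An *open* graph comes from two paths of opposite signs, with $N-1$ slots each, joining the same two extra vertices. These two *ends* have degree two. Open graphs are automatically connected.

For fixed $\ell$ and small $\varepsilon$, every graph has at most $N^2$ edges. Call a block *big* if it has at least three slots. A pair contributes a factor of modulus at most one to $c(\Gamma)$. A big block of size $n$ contributes at most $n^{2n}(CN)^n\le N^{6n}$.

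Finally, we set every $g(x)$ to zero for $|x|>N^2/\varepsilon$. By (4.2), this changes (4.10) and (4.11) by at most $\exp(C\ell N|\log\varepsilon|-cN^2)$, which is negligible. The bounds (4.8) and (4.9) remain valid. All vertices of a graph now lie within the distance
$$R:=N^4/\varepsilon$$
of one another.

## 5 The non-ladder graphs

### 5.1 Combinatorics

**Definition 5.1.** A *bond* is the set of all edges between two adjacent vertices. It is *balanced* if it consists of exactly two edges, and their signs are opposite. A vertex is *regular* if it has degree four and lies on two balanced bonds. A block that is not regular is a *defect*. The *complexity* $m$ of a graph is the number of slots in its defects.

Thus $m=0$ or $m\ge2$, and $|c(\Gamma)|\le N^{6m}$.

**Lemma 5.2.** *(a) A closed graph with $m=0$ consists of two cycles of opposite signs and equal length $n$, paired by one of the $n$ rotations or $n$ reflections. The only open graph with $m=0$ is a path of balanced bonds.*

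*(b) For $m\ge2$, the sums (4.10) and (4.11) contain at most $N^{Cm}$ graphs of complexity $m$.*

*Proof.* The two slots of a regular vertex have opposite signs. We call them partners. If two neighbouring slots are regular, the edge between them is parallel to an edge of the opposite sign. That edge joins their partners, so the partners are neighbours too. Hence the partners of a run of consecutive regular slots are determined by the first partner and a direction.

If a whole cycle is regular, its partners form a whole cycle, and the two make up a connected component. This proves (a) for closed graphs. In an open graph with $m=0$ the first slots of the two paths are partners, and this determines the rest.

If $m\ge2$, it follows that every cycle contains a defect slot. So $\ell\le m$, and the lengths of the cycles can be chosen in at most $N^m$ ways. The defects can be chosen in at most $N^{4m}$ ways. They leave at most $m+2$ runs, with at most $2N^2$ choices for each. $\square$

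**Proposition 5.3.** *There is $c_2>0$ such that every closed graph of complexity $m\ge2$ satisfies*
$$|\operatorname{Val}(\Gamma)|\le\Lambda^d\,(N^C\varepsilon^{c_2})^m .$$
*For open graphs the same bound holds with an extra factor $\varepsilon^{-6}$.*

The idea is the following. A typical value of $|g|$ is $\varepsilon^{d/2}$, and a vertex ranges over about $\varepsilon^{-d}$ sites. A closed graph made of pairs has twice as many edges as vertices. So, in absolute value, all such graphs have roughly the size $\Lambda^d$. Short edges and big blocks reduce the available volume. If there are few of them, we gain from the oscillation of $g$ through (4.9).

### 5.2 Removing long ladders

Let $m\ge2$. The regular vertices are the interior vertices of maximal *chains* $v_0,v_1,\dots,v_n$ of balanced bonds, where $v_0$ and $v_n$ are not regular. Whenever $n>4$, we sum over the positions of $v_4,\dots,v_{n-1}$.

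The resulting kernel between $v_3$ and $v_n$ is a convolution of at most $N^2$ products of two kernels $g$. Each product has $\ell^1$ norm at most one by (4.8). If the total displacement is $x$, some step has length at least $|x|/N^2$. We bound this step pointwise and sum over the others. The kernel is therefore at most $N^C\varepsilon\langle x\rangle^{-2a}$. No constant is lost per step; this is the role of the Ward identity.

We write this kernel as a product of two functions of equal modulus and regard them as the edges of a balanced bond. In the *reduced graph* obtained in this way, every edge satisfies
$$|g_e(x)|\le N^C\varepsilon^{1/2}\langle x\rangle^{-a}. \tag{5.1}$$
The value, the defects and the unbalanced bonds are unchanged. A closed reduced graph still has at least eight edges. There are at most $(m+2)/2$ chains, each with at most three regular vertices. Hence the reduced graph has at most $4m+8\le8m$ edges.

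A *triple* is a bond of three edges between two vertices of degree four. Different triples have no common vertex. Two vertices of degree four cannot be joined by four edges, since they would form the entire graph.

Put
$$\delta=10^{-4}c_1,\qquad r=\lceil\varepsilon^{-1+\delta}\rceil,\qquad\chi(x)=\prod_{j=1}^d(1-|x_j|/r)_+ .$$
On every edge outside the triples, we split $g_e$ into a *short* part $g_e\chi$ and a *long* part $g_e(1-\chi)$. Since $a\le1$ and $1-\chi(x)\le d|x|/r$,
$$|g_e\chi|\le N^C\varepsilon^{d/2-1},\qquad|g_e(1-\chi)|\le N^C\varepsilon^{d/2-\delta}. \tag{5.2}$$
The function $\chi$ is positive definite and $\chi(0)=1$, so it is an average of characters. Multiplication by a translate of $\chi$ or $1-\chi$ therefore increases $\|\cdot\|_*$ by a factor at most two.

The splitting gives at most $2^{8m}$ terms. We fix one of them. Let $h$ be the number of its short edges plus the number of slots in big blocks.

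### 5.3 Apriori bound: the case $h\ge\delta m$

Here we take absolute values. Define $J$ by $2^J\le2R<2^{J+1}$. Assign to each edge a scale $i_e\in\{0,\dots,J\}$, and restrict its displacement to $2^{i_e}\le\langle x\rangle<2^{i_e+1}$. There are at most $N^{Cm}$ assignments.

Fix an assignment, and let $T$ be a spanning tree that minimizes $\sum_{e\in T}i_e$. Summing the positions along $T$ and using (5.1), we bound the contribution by
$$N^{Cm}L^d\prod_e2^{-J/2-ai_e}\prod_{e\in T}2^{d\,i_e}. \tag{5.3}$$

For $0\le i<J$, keep all vertices but only the edges with $i_e\le i$. For a connected component $\mathcal C$ of this graph, let $n_{\mathcal C}$ be its number of edges. Let $S_{\mathcal C}$ be half the sum of the degrees that its vertices have in the reduced graph.

The total number of edges is $\sum_{\mathcal C}S_{\mathcal C}$. The number with $i_e>i$ is $\sum_{\mathcal C}(S_{\mathcal C}-n_{\mathcal C})$. By the minimality of $T$, the number of tree edges with $i_e>i$ is the number of components minus one. So (5.3) equals
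$$N^{Cm}L^d2^{-dJ}\prod_{i=0}^{J-1}\prod_{\mathcal C}2^{-\omega(\mathcal C)},\qquad\omega(\mathcal C)=\tfrac12S_{\mathcal C}+a(S_{\mathcal C}-n_{\mathcal C})-d . \tag{5.4}$$

We estimate $\omega$, writing $S=S_{\mathcal C}$. For a component containing no end, the possibilities are as follows.

* It is a single vertex. Then $\omega=d(S-2)/2$. This is zero for a pair, and at least $S/3$ for a big block.
* It consists of two vertices of degree four. Then $\omega\ge1$ if $n_{\mathcal C}\le2$. For a full triple, $\omega=(3-d)/2\ge0$.
* It is the entire closed graph. Then $S\ge8$ and $\omega=S/2-d\ge S/8$.
* In all other cases $S\ge5$ and $S-n_{\mathcal C}\ge1$. Then $\omega\ge S/2-2\ge S/10$.

A component containing an end has $\omega\ge S/10-3$, and there are at most two of these.

Thus, for closed graphs, $\omega\ge0$ always, and $\omega\ge S/10$ except for isolated pairs and triples. When $2^i\ge Cr$, every short edge and every big block belongs to a component of neither exceptional type. At such scales $\sum_{\mathcal C}\omega(\mathcal C)\ge h/20$. There are at least $\delta\log_2(1/\varepsilon)$ such scales. Since $L^d2^{-dJ}\le\Lambda^d$, the term is bounded by
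$$N^{Cm}\Lambda^d\varepsilon^{\delta h/20}\le N^{Cm}\Lambda^d\varepsilon^{\delta^2m/20}. \tag{5.5}$$
For open graphs we lose at most $2^{6J}\le N^C\varepsilon^{-6}$.

### 5.4 Gain from separated bonds: the case $h<\delta m$

**Step 1: merging the triples.** For each triple, we fix the difference of the positions of its two vertices. These differences are summed last, in absolute value. By (5.1), each such sum gives at most
$$N^C\varepsilon^{3/2}\sum_{|x|\le R}\langle x\rangle^{-3a}\le N^C\varepsilon^{3d/2}\varepsilon^{-d}. \tag{5.6}$$
The two vertices now act as one vertex of degree two, and the adjacent kernels are translated.

The two edges leaving a triple have the same sign. Indeed, each cycle or path uses an even number of them, so both belong to the same cycle or path.

**Step 2: selecting the bonds.** In the merged graph, call a bond *good* if neither of its vertices is big, and it consists either of one edge or of two edges with the same sign. The bounds (4.9) apply to good bonds, up to a factor four from the cutoffs.

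Every defect of degree four that is not adjacent to a big block lies, after the merging, on a good bond. If it belongs to a triple, this follows from Step 1. Otherwise it lies on a single edge or on an unbalanced double bond. The merging does not affect double bonds, and it can only turn a single edge into a double bond with equal signs.

There are at least $(m-h)/2-2h\ge m/3$ such defects. A good bond accounts for at most four of them, so there are at least $m/12$ good bonds.

Choose a good bond, discard all good bonds that touch its vertices or their neighbours, and repeat. Each choice removes at most $32$ good bonds. We obtain at least $m/400$ *selected* bonds. They have no common vertex, and no edge joins two of them.

**Step 3: summation.** Let $B\subset\mathbb T_L$ be the ball of radius $R$ about the origin; then $|B|\ge\varepsilon^{-d}$. By translation invariance, we may restrict one vertex to $B$ and multiply by $L^d/|B|\le\Lambda^d$. Every other vertex can then be restricted to the ball of radius $2R$. So each vertex ranges over a fixed set of at most $N^C\varepsilon^{-d}$ sites.

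Fix the positions of all vertices outside the selected bonds. The remaining sum factorizes over these bonds. A selected bond with kernel $W$ gives
$$\Big|\sum_{x,x'}\psi_1(x)W(x-x')\psi_2(x')\Big|\le N^C\varepsilon^{-d}\,\|W\|_*\|\psi_1\|_\infty\|\psi_2\|_\infty , \tag{5.7}$$
where $\psi_1,\psi_2$ contain the other edges at its two vertices and the restrictions on their positions. We bound all edges outside the triples and the selected bonds by (5.2). The other vertices are summed trivially.

To collect the powers, allot $\varepsilon^{-d}$ to each vertex and $\varepsilon^{d/2}$ to each edge of the reduced graph. The product of these allotments is $\prod_v\varepsilon^{d(\deg v-4)/4}$. It is at most one for a closed graph, and at most $\varepsilon^{-d}$ for an open one. Up to powers of $N$, the actual bounds compare with the allotments as follows.

* By (5.6), a triple uses the allotment of its three edges and one vertex.
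* By (5.2), a long edge loses at most $\varepsilon^{-\delta}$, and a short edge at most $\varepsilon^{-1}$.
* A selected single edge with its two vertices gives $\varepsilon^{-d-1/2}$ instead of $\varepsilon^{-3d/2}$.
* A selected double bond with its two vertices gives $\varepsilon^{-d+c_1}$ instead of $\varepsilon^{-d}$.

Every selected bond thus gains at least $\varepsilon^{c_1}$. For a closed graph, the term is bounded by
$$N^{Cm}\Lambda^d\varepsilon^{c_1m/400-8\delta m-h}\le N^{Cm}\Lambda^d\varepsilon^{c_1m/1000}.$$
For an open graph there is an extra factor $\varepsilon^{-3}$. Together with (5.5), this proves Proposition 5.3 with $c_2=\delta^2/20$. $\square$

### 5.5 Proof of (3.1) and (3.3)

By Lemma 5.2 and Proposition 5.3, the graphs with $m\ge2$ contribute to (4.10) at most
$$\Lambda^d\sum_{m\ge2}(N^C\varepsilon^{c_2})^m .$$
Here $C$ and $c_2$ depend neither on $\kappa$ nor on $\ell$. We now fix $\kappa$ so small that $N^C\varepsilon^{c_2}\le\varepsilon^{2\kappa}$. The sum is then $O(\varepsilon^{4\kappa}\Lambda^d)$.

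The graphs with $m=0$ occur only for $\ell=2$ and opposite half planes. By Lemma 5.2(a), their sum is
$$\mathcal L(z_1,z_2)=\sum_{n=4}^N\frac1n\big(\operatorname{Tr}K_+^n+\operatorname{Tr}K_-^n\big),\qquad K_\pm(x)=s\,G_{w_1}^\circ(x)G_{w_2}^\circ(\pm x), \tag{5.8}$$
where $K_\pm$ act by convolution. This proves (3.3).

The open graph with $m=0$ has value at most $L^d$, by (4.8). So (4.11) and (4.7) give
$$\mathbf E\|A^N\|_{\rm HS}^2\le CN^2\varepsilon^{-6}L^d\exp(-c\varepsilon^{-\kappa}).$$
By (2.5), this proves (3.1). $\square$

## 6 Terms of low order

Here we prove (3.2), that is, $\operatorname{Var}(\partial_z\Phi_n)\lesssim\varepsilon^{d-2}L^d$ for $n\le3$. Recall that $\partial_z\sigma$ and $\partial_z\theta$ are bounded on $\mathcal Z$.

The variable $\partial_z\Phi_1$ is a sum of $L^d$ independent terms. Each is a Lipschitz function of $\lambda V_x$ with a bounded constant. Its variance is at most $C\varepsilon L^d$, which suffices since $d\le3$.

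Next, $\Phi_2=\frac12\sum_{x\ne x'}G_w(x-x')G_w(x'-x)\,t_xt_{x'}$. The variables $\partial_zt_x$ are centred and bounded. Independence, (4.1) and (4.2) give
$$\operatorname{Var}(\partial_z\Phi_2)\le CL^d\sum_x\Big(\varepsilon^2|G_w(x)|^2|\partial_wG_w(-x)|^2+\varepsilon|G_w(x)|^4\Big)\lesssim L^d(\varepsilon^{d-2}+\varepsilon).$$

The three sites in $\Phi_3$ are distinct. Young's inequality and (4.5) give
$$\mathbf E|\Phi_3|^2\le CL^d\,\big\|\varepsilon|G_w|^2\big\|_{\ell^{3/2}}^3\lesssim\varepsilon^dL^d$$
throughout $\mathbb D$. Cauchy's estimate costs a factor $\varepsilon^{-2}$ and gives the claim. $\square$

## 7 Computing the main term

Here we prove (3.4). Write $\partial_i=\partial_{z_i}$ and define
$$k(q)=s\sum_{x\in\mathbb Z^d\setminus\{0\}}G_{w_1}^\infty(x)G_{w_2}^\infty(x)e^{-iq\cdot x}.$$
The flux phases from (4.4) cancel in $K_-$ and add in $K_+$. So the eigenvalues of $K_-$ and $K_+$ are, up to negligible errors, the numbers $k(q)$ with $q\in Q_0:=Q\cap[-\pi,\pi)^d$. This holds on $\mathbb D^2$, and hence also for derivatives in $z_1,z_2$.

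By (4.7) and the Schwarz inequality, $|k|\le1-c\varepsilon^{2\kappa}$ on $\mathcal Z^2$. We can therefore differentiate (5.8) and extend the sum to $n=\infty$. Up to a negligible error,
$$\partial_1\partial_2\mathcal L=\sum_{q\in Q_0}\bigg[\frac{k^2(3-2k)}{(1-k)^2}\,\partial_1k\,\partial_2k+\frac{k^3}{1-k}\,\partial_1\partial_2k\bigg]. \tag{7.1}$$
Let $k^\#$ be any of $k$, $\varepsilon\partial_ik$, $\varepsilon^2\partial_1\partial_2k$. By (4.5), the Hausdorff–Young inequality and Cauchy's estimate,
$$|k^\#|\lesssim1,\qquad\sum_{q\in Q_0}|k^\#(q)|^3\lesssim\Lambda^d . \tag{7.2}$$

Put $\xi=q/\varepsilon$ and $v=u+|\xi|^2$.

**Lemma 7.1.** *For $q\in[-\pi,\pi]^d$,*
$$|1-k(q)|\ge c\,y\min(1,v). \tag{7.3}$$
*For $|\xi|\le1$,*
$$1-k(q)=\frac{D|q|^2-i(z_1-z_2)}\gamma+\widetilde O(v^2),\qquad\gamma^2\,\partial_1k\,\partial_2k=1+\widetilde O(v). \tag{7.4}$$

*Proof.* Let $\psi_1(p)=(e(p+q)-w_1)^{-1}$ and $\psi_2(p)=(e(p)-\bar w_2)^{-1}$. By (2.2),
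$$k=\varepsilon\int\psi_1\bar\psi_2\,dp+O(\lambda),\qquad\varepsilon\|\psi_i\|_2^2=\mu(z_i)^2+O(\lambda).$$
Since $uy\ge\varepsilon^{2\kappa}\gg\lambda$, (4.7) gives
$$\operatorname{Re}(1-k)\ge c\,uy+\tfrac\varepsilon2\|\psi_1-\psi_2\|_2^2 .$$
This proves (7.3) if $|q|\le C'\eta$, for any fixed $C'$.

For larger $q$ we use Lemma A.1(c). The function $p\mapsto e(p+q)-e(p)$ has gradient $O(|q|)$, and has modulus at least $c|q|$ somewhere on the Fermi surface. So its modulus is at least $c|q|/2$ on a subset of $\{|e(p)-E|\le\varepsilon\}$ of measure at least $c\varepsilon$. We also have $|w_1-\bar w_2|\le C\eta$. If $C'$ is large, then on this subset
$$|\psi_1-\psi_2|\ge c\,\varepsilon^{-1}\min(1,|\xi|).$$
This proves (7.3).

By (2.2), $w_1-w_2=i\gamma(1+O(u))$. The Ward identity (4.6) and Cauchy's estimate give
$$1-k(0)=\frac{-i(z_1-z_2)}\gamma+O(u^2),\qquad\gamma\,\partial_1k(0)=i+O(u),\qquad\gamma\,\partial_2k(0)=-i+O(u).$$
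By the cubic symmetry of $G^\infty_w$ and the moment bounds (4.5),
$$k(q)=k(0)-\frac{m_2}{2d}|q|^2+\widetilde O(|\xi|^4),\qquad\varepsilon\partial_ik(q)=\varepsilon\partial_ik(0)+\widetilde O(|\xi|^2).$$
Here, by Parseval's identity,
$$m_2=s\sum_x|x|^2G_{w_1}^\infty(x)G_{w_2}^\infty(x)=s\int\frac{|\nabla e(p)|^2\,dp}{(e(p)-w_1)^2(e(p)-w_2)^2}.$$
We use the coarea formula and replace the energy density by its value $\rho_2$ at $E$. The relative error is $O(\varepsilon)$. Since
$$\int_{-\infty}^\infty\frac{d\omega}{(\omega-w_1)^2(\omega-w_2)^2}=\frac{-4\pi i}{(w_1-w_2)^3},$$
we obtain
$$m_2=\frac{4\pi\varepsilon\rho_2}{\gamma^3}(1+O(u))=\frac{2dD}\gamma(1+O(u)).$$
This proves (7.4). $\square$

We multiply (7.1) by $\eta^2$. By (7.2), (7.3) and Hölder's inequality, the terms with $|\xi|>1$ contribute $\widetilde O(y^{-2}u^2\Lambda^d)$. The terms with $|\xi|>1$ in the sum in (3.4) contribute $O(u^2\Lambda^d)$, because $d<4$.

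For $|\xi|\le1$, the main term of $1-k$ in (7.4) has real part at least $cyv$. By Lemma 7.1, the summand therefore equals
$$\frac{\eta^2}{\big(D|q|^2-i(z_1-z_2)\big)^2}+\widetilde O\Big(\frac{u^2}{y^4\,v}\Big).$$
The points $\xi$ form two translates of a lattice with spacing $2\pi/\Lambda$. As $d\ge2$,
$$\sum_{|\xi|\le1}\frac1{u+|\xi|^2}\lesssim\frac1u+\Lambda^d .$$
This proves (3.4), and completes the proofs of Lemma 3.1 and Theorem 1.1. $\square$

## Appendix A. Geometry of the Fermi surface

**Lemma A.1.** *Let $2d-4<E<2d$ and $\mathcal F=\{p\in[-\pi,\pi]^d:e(p)=E\}$.*

*(a) $\mathcal F$ is a compact connected analytic hypersurface in $(-\pi,\pi)^d$, and $\nabla e\neq0$ on it.*

*(b) Its Gaussian curvature does not vanish.*

*(c) $\max_{p\in\mathcal F}|e(p+q)-E|\ge c|q|$ for $q\in[-\pi,\pi]^d$.*

*Proof.* (a) The critical values of $e$ are $2d-4j$, and $e\le2d-4$ on the boundary of the cube. Also $e$ decreases strictly along rays from the origin. So $\mathcal F$ is a radial graph over the sphere.

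(b) Write $b_j=\cos p_j$ and $s_j=\sin p_j$, so that $\sum_jb_j>d-2$. It suffices to show that $\sum_jb_j\xi_j^2>0$ whenever $\xi\ne0$ and $\sum_js_j\xi_j=0$. This is clear if all $b_j$ are positive.

Otherwise exactly one of them, say $b_d$, is non-positive, and $\sum_{j<d}(1-b_j)<1-|b_d|$. In particular $s_d\neq0$, and $b_j>|b_d|$ for $j<d$. Hence
$$|b_d|\sum_{j<d}\frac{s_j^2}{b_j}\le(1+|b_d|)\sum_{j<d}(1-b_j)<s_d^2 .$$
The Schwarz inequality applied to $s_d\xi_d=-\sum_{j<d}s_j\xi_j$ now gives $|b_d|\xi_d^2<\sum_{j<d}b_j\xi_j^2$.

(c) The normals of a compact hypersurface take all directions. This gives the bound for small $q$.

If the maximum vanished for some $q$, the connected set $\mathcal F+q$ would lie in one of the disjoint compact sets $\mathcal F+2\pi n$. A compact set contains no nontrivial translate of itself, so $q=0$. The bound for the remaining $q$ follows by compactness. $\square$
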